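# The growth functions of nil algebras and of simple algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinite-dimensional finitely generated nil algebras of Gelfand–Kirillov dimension 2 over every field, and of exactly quadratic growth over every countable field. More generally, let f be any nondecreasing submultiplicative function of at least quadratic growth. We show that f is equivalent to the growth function of a simple algebra over every field. It is also equivalent to the growth function of a nil algebra, except possibly when f ∼ n² and the field is uncountable. This determines the growth types of simple algebras. It also proves a conjecture of Alahmadi, Alsulami, Jain and Zelmanov over countable fields, and over all fields apart from that one case.

## 1. Introduction

Let A be an associative algebra over a field F, generated by a finite-dimensional subspace V. Its growth function is γ_A(n) = dim(F + V + ⋯ + Vⁿ), where a unit is adjoined if necessary. As in [KL, GZ, GLMZ], we write f ≼ g if f(n) ≤ Cg(Cn) for some C and all n. We write f ∼ g if f ≼ g and g ≼ f.

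Call f: ℕ → [1,∞) **admissible** if it is nondecreasing, f(m+n) ≤ f(m)f(n) for all m and n, and f ≽ n². By Bergman's gap theorem [KL], every growth function is either at most linear or admissible.

Alahmadi, Alsulami, Jain and Zelmanov [AAJZ] conjectured that every growth function faster than linear is equivalent to that of a primitive algebra, and to that of a nil algebra; see also [G2, Conjecture 1.5]. The nil case is a quantitative form of the Kurosh problem. Greenfeld [G1, Question 5.1] asked for the possible growth types of simple algebras.

### Previous results

Golod [Go] constructed infinite-dimensional finitely generated nil algebras over every field. They have exponential growth. For slower growth the following was known.

- Over countable fields, Lenagan and Smoktunowicz [LS] constructed an infinite-dimensional nil algebra of finite Gelfand–Kirillov (GK) dimension. With Young [LSY] they lowered the bound to 3. In GK dimension 2, Jacobson radical examples were known over countable fields [SB, SY].
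- Over arbitrary fields, Bell and Young [BY] obtained nil algebras whose growth lies below any given superpolynomial function. No example of polynomial growth was known over an uncountable field.
- Greenfeld and Zelmanov [GZ] obtained nil algebras with f(n/δ(n)) ≼ γ(n) ≼ p(n)f(n). Here δ tends to infinity arbitrarily slowly, and p is polynomial over countable fields and superpolynomial in general.

Greenfeld [G1] realized by primitive algebras the admissible functions satisfying f(Cn) ≥ nf(n). Building on Nekrashevych [N], Greenfeld, Leemann, Moreira and Zelmanov [GLMZ] realized by simple algebras all functions n²g(n) with g nondecreasing and submultiplicative. This omits, for example, every nonquadratic function that returns to quadratic size infinitely often.

### New results

**Theorem A.** *Let f be admissible and let F be a field. Assume that*

*(a) F is countable, or*

*(b) f ≁ n².*

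*Then there is a finitely generated nil F-algebra with growth ∼ f. In case (b) it can be taken graded and generated in degree one.*

**Theorem B.** *For every admissible f and every field F, there is a finitely generated simple unital F-algebra with growth ∼ f.*

Applying Theorem A to (n+1)^α and to (n+1)² log₂(n+3) gives the following.

**Corollary C.** *Over every field, every real number α ≥ 2 is the GK dimension of a finitely generated nil algebra. Over every countable field there is a nil algebra of quadratic growth.*

Algebras of linear growth satisfy a polynomial identity [SSW], and a finitely generated PI algebra that is nil or primitive is finite-dimensional. So the bound 2 is optimal. Since simple unital algebras are primitive, we also obtain a classification.

**Corollary D.** *Over any field, the following classes coincide up to ∼:*

1. *the admissible functions;*
2. *the growth functions of algebras, other than those that are at most linear;*
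3. *the growth functions of infinite-dimensional primitive algebras;*
4. *the growth functions of infinite-dimensional simple algebras.*

*They also coincide with the growth functions of infinite-dimensional nil algebras, with the possible exception of n² over an uncountable field.*

We do not decide this exceptional case.

**The equivalence relation.** Some papers, including [G1], use a finer relation with no constant outside the function. For that relation, the characterization of growth functions involves their discrete derivatives [BZ, G2]. If f(Cn) ≥ 2f(n) for some C and all n, the outer constants can be absorbed, and Theorems A and B hold for the finer relation as well. This covers all powers n^α and all functions treated in [G1].

### Methods

We describe a nil algebra by its dual coalgebra rather than by its relations. An element a is nilpotent as soon as the long elements of the coalgebra vanish on a certain pair of matrices over F[t], which represents the series (1−ta)⁻¹. We arrange this by iterated substitutions, padded with long powers of one letter so that they cost almost no growth.

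The facts about rational series that we use are classical, going back to Schützenberger and Fliess [BR]; we include the proofs. The use of sparse words to adjust growth is inspired by Bell and Zelmanov [BZ].

For Theorem B we use partial translations of ℤ, in the spirit of [N], and add shortcuts of unbounded length. The lower bound on growth then holds in every nonzero quotient.

## 2. Numerical preliminaries

Logarithms are to base 2. Constants implied by O(·) are absolute.

If inf_n (log f(n))/n > 0, then f ∼ 2ⁿ. In that case Golod's graded nil algebras prove Theorem A. The Leavitt algebra L(1,2), which is simple [L] and contains a free algebra of rank two, proves Theorem B.

So assume from now on that this infimum is 0. Replacing f by max(f(n), (n+1)²), which is admissible and equivalent to f, assume also that

$$f(n)\ge (n+1)^2 .$$

Put θ(N) = min_{n≤N} (log f(n))/n. This is nonincreasing and tends to 0. We have

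$$2^{\theta(N)n}\le f(n)\ \ (n\le N),\qquad f(N)\le 2^{2\theta(N)N},\qquad \theta(N)\ge \frac{\log(N+1)}{N}.\tag{2.1}$$

The middle inequality follows from f(N) ≤ f(n)^{⌈N/n⌉} ≤ f(n)^{2N/n} for n ≤ N.

Let ℓ be a positive integer. Say that N is **large for ℓ** if θ(N) ≤ 1/(2ℓ²). In that case let d = d(N,ℓ) be the least positive integer such that

$$\log(d+1)\le \theta(N)\,d\ell .\tag{2.2}$$

For fixed ℓ, it is nondecreasing in N.

**Lemma 2.1.** *We have d ≥ 2ℓ and dℓ ≤ 2N. There is a positive integer q with d^q ≥ f(N) and qdℓ ≤ 6N.*

*Proof.* Write θ = θ(N). The first claim follows from 1 ≤ θdℓ ≤ d/(2ℓ).

By (2.1), we have ℓ ≤ N, and the integer ⌈N/ℓ⌉ satisfies (2.2). Hence dℓ ≤ N + ℓ ≤ 2N.

Minimality of d gives log d > θ(d−1)ℓ ≥ θdℓ/2. For q = ⌈log f(N)/log d⌉ we therefore get

$$qd\ell\le d\ell+2\theta N\,d\ell/\log d\le 6N.\qquad ∎$$

Call a set of integers *d-separated* if its distinct elements differ by at least d. For real m ≥ d,

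$$\#\{d\text{-separated subsets of }[1,m]\}\le (d+1)^{2m/d},\qquad m+1\le (d+1)^{m/d}.\tag{2.3}$$

For the first inequality, cut the interval into ⌈m/d⌉ blocks of length at most d. The second is Bernoulli's inequality.

## 3. Closed spaces and substitutions

### 3.1. Duality

Let T = F⟨x,y⟩. Let T₊ be the ideal of polynomials without constant term, and T_{≤n} the space of polynomials of degree at most n. Let π_n: T → T_{≤n} be truncation, where n may be any nonnegative real number.

Write P_w for the coefficient of the word w in P, and P(0) for the constant term. Put ⟨P,Q⟩ = Σ_w P_wQ_w. For words u and v define

$$u^{-1}Pv^{-1}=\sum_w P_{uwv}\,w .$$

We call u⁻¹P a *left quotient* of P and Pv⁻¹ a *right quotient*. For a letter z,

$$z^{-1}(PQ)=(z^{-1}P)Q+P(0)\,z^{-1}Q.\tag{3.1}$$

A subspace of T is **closed** if it is stable under left and right quotients. Write [S] for the smallest closed subspace containing S.

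Let C be a nonzero closed subspace. It contains 1, as one sees by taking the quotient of a nonzero element by a longest word in its support. Since ⟨uav,P⟩ = ⟨a,u⁻¹Pv⁻¹⟩, the space C^⊥ is an ideal contained in T₊. Define

$$A(C)=T_+/C^\perp .$$

The space C^⊥ ∩ T_{≤n} is the annihilator of π_n(C) in T_{≤n}. So the growth function of A(C) is

$$\gamma_C(n)=\dim \pi_n(C).$$

If C is graded, so is A(C).

The **rank** r(P) of a polynomial is the rank of the matrix (P_{uv})_{u,v}. It equals the dimension of the span of the left quotients of P, and also that of the right quotients. We have

$$r(P+Q),\ r(PQ)\le r(P)+r(Q),\qquad \dim[P]\le r(P)^2,\qquad \deg P<r(P)\ \ (P\neq0).\tag{3.2}$$

The bound for sums is clear, and the bound for products follows from (3.1). The bound on dim[P] holds because left and right quotients commute. For the last bound, the quotients of P by the prefixes of a longest word in its support have distinct degrees.

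### 3.2. Substitutions

A **substitution of length ℓ ≥ 1** is a unital endomorphism Φ of T such that Φ(x) and Φ(y) have no terms of degree less than ℓ and have linearly independent components of degree ℓ.

Tensor powers of an injective linear map are injective. Looking at components of lowest degree, we conclude that substitutions are injective and that lengths multiply under composition.

Put r(Φ) = max(r(Φ(x)), r(Φ(y))), and call Φ **tame** if r(Φ) < 4ℓ. For a closed subspace D, write Φ[D] = [Φ(D)].

**Lemma 3.1.** *Let Φ be a tame substitution of length ℓ.*

1. *For every nonzero closed D, we have γ_{Φ[D]}(n) ≤ 96ℓ² γ_D(n/ℓ).*
2. *If an ideal I contains Φ(x) and Φ(y), then Φ[T] ⊆ T_{≤8ℓ} + I.*

*Proof.* Let U be the span of the left quotients of Φ(x) and Φ(y). Let U′ be the span of their right quotients, and let H = [Φ(x),Φ(y)]. By (3.2), these spaces lie in T_{≤4ℓ}, and

$$\dim U,\ \dim U'\le 8\ell,\qquad \dim H\le 32\ell^2 .$$

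We claim that

$$\Phi[D]\subseteq H+U\,\Phi(D)\,U'.\tag{3.3}$$

The right side contains Φ(D), because 1 ∈ U ∩ U′. It remains to see that it is closed. Let b ∈ U, Q ∈ D and b′ ∈ U′, and let z be a letter. By (3.1),

$$z^{-1}\big(b\Phi(Q)b'\big)=(z^{-1}b)\Phi(Q)b'+b(0)\Big(Q(0)\,z^{-1}b'+\sum_{z'\in\{x,y\}}\big(z^{-1}\Phi(z')\big)\,\Phi(z'^{-1}Q)\,b'\Big).$$

Every term belongs to the right side of (3.3). Right quotients are treated symmetrically. This proves (3.3).

The truncation π_n(bΦ(Q)b′) depends on Q only through π_{n/ℓ}(Q). Hence

$$\gamma_{\Phi[D]}(n)\le 32\ell^2+64\ell^2\gamma_D(n/\ell),$$

which gives (1). Part (2) follows from (3.3) and Φ(T) ⊆ F + I. ∎

### 3.3. A criterion for nilpotence

**Lemma 3.2.** *For each a ∈ T₊ there are an integer m and a unital F-algebra homomorphism μ_a: T → M_m(F[t]) with the following property. If a nonzero closed space C satisfies C ⊆ T_{≤h} + ker μ_a, then a^{h+1} = 0 in A(C).*

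*Proof.* Consider the formal series s = Σ_{j≥0} t^j a^j in x and y, with coefficients in F[t]. It satisfies s = 1 + tas.

Define a right action of T on the finite free F[t]-module F[t] ⊗ T_{≤deg a} by

$$b\cdot z=z^{-1}b+t\,b(0)\,z^{-1}a\qquad(z=x,y).$$

Let μ_a be the corresponding matrix representation.

Formula (3.1), which also holds for series, gives z⁻¹(bs) = (b·z)s. Hence w⁻¹s = (1·w)s for every word w. Taking constant terms and extending linearly, we obtain

$$\sum_{j\ge 0}t^j\langle a^j,P\rangle=(1\cdot P)(0)\qquad(P\in T).$$

Thus every power of a is orthogonal to ker μ_a. Also a^{h+1} is orthogonal to T_{≤h}. So a^{h+1} ∈ C^⊥. ∎

## 4. Proof of Theorem A

### 4.1. A tower of substitutions

We construct tame substitutions Φ_k of lengths ℓ_k, together with integers B₀ < B₁ < ⋯ such that B_k is large for ℓ_k.

Start with Φ₀ = id, which has ℓ₀ = 1 and r(Φ₀) = 2, and choose B₀. Given Φ_{k−1} and B_{k−1}, first choose a nonzero polynomial R_k as follows.

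**Case (a): F is countable.** Fix in advance an enumeration a₁, a₂, … of T₊. Put

$$X=\mu_{a_k}\Phi_{k-1}(x),\qquad Y=\mu_{a_k}\Phi_{k-1}(y).$$

Suppose these are m × m matrices with entries of degree at most δ in t. The (h+1)² matrices X^iYX^j with 0 ≤ i,j ≤ h lie in an F-space of dimension m²((2h+1)δ+1). For large h they are linearly dependent over F. Choose

$$R_k=\sum_{i,j}c_{ij}\,x^iyx^j\ne0\quad\text{with}\quad R_k(X,Y)=0,$$

and put κ_k = 0.

**Case (b): f(n)/n² is unbounded.** Take the classical identity of algebraicity

$$R_k=\sum_{\sigma\in \mathrm{Sym}\{0,\dots,k\}}\operatorname{sgn}(\sigma)\,x^{\sigma(0)}y\,x^{\sigma(1)}y\cdots y\,x^{\sigma(k)} .$$

It is nonzero and homogeneous. It is alternating in 1, x, …, x^k, so by the Cayley–Hamilton theorem it vanishes on M_k(F[t]). Put κ_k = 2r(R_k)².

In both cases κ_k is known in advance, and every word in the support of R_k contains y. For an integer L = L_k ≥ 2, to be chosen below, define

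$$\varphi_k(x)=x^{L}R_kx^{L},\qquad \varphi_k(y)=x^{L+1}R_kx^{L-1},\qquad \Phi_k=\Phi_{k-1}\circ\varphi_k .$$

Let o_k be the lowest degree occurring in R_k. The lowest components of φ_k(x) and φ_k(y) are linearly independent, since the least number of initial x's in their supports differs by one. So φ_k is a substitution, and

$$\ell_k=(2L+o_k)\,\ell_{k-1}.$$

Choose L so that

$$\Phi_k\text{ is tame},\qquad B_{k-1}\le \ell_k\le 3L_k\ell_{k-1},\qquad \kappa_{k+1}\ell_k^2\le f(\ell_k).\tag{4.1}$$

To see that this is possible, note that (3.2) gives

$$r(\Phi_k)\le 2L\,r(\Phi_{k-1})+r(\Phi_{k-1}(R_k)).$$

The last term does not depend on L, and the inequality r(Φ_{k−1}) < 4ℓ_{k−1} is strict. So the first two conditions in (4.1) hold for all large L.

The third condition is automatic in case (a). In case (b) there are arbitrarily large n with f(n) ≥ 4κ_{k+1}n². The possible values of ℓ_k form an arithmetic progression, so we can take ℓ_k ∈ [n,2n] for such an n.

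Finally choose B_k > B_{k−1} large for ℓ_k. This completes the induction.

The spaces Φ_k[T] decrease with k. By the choice of the R_k,

$$\text{for every }a\in T_+\text{ there is }k\text{ with }\Phi_k(x),\Phi_k(y)\in\ker\mu_a.\tag{4.2}$$

In case (b), take k to be the size of the matrices in μ_a.

**Lemma 4.1.** *If k ≥ 2 and ℓ_{k−1} ≤ n < ℓ_k, then γ_{Φ_k[T]}(n) = O(f(n)).*

*Proof.* Write R = R_k and L = L_k. We first show that

$$\gamma_{\varphi_k[T]}(m)\le 3(m+1)^2+\kappa_k\qquad(0\le m\le L).\tag{4.3}$$

For a word w, the polynomial φ_k(w) is a product of powers of x and copies of R. Consecutive copies of R are separated by at least 2L−1 letters x.

In case (a), a subword of length at most L of a word in the support of φ_k(w) therefore contains at most one y. There are at most (m+1)² such words of length at most m.

In case (b), φ_k(w) is homogeneous. A quotient u⁻¹φ_k(w)v⁻¹ of degree at most m retains an interval of positions that meets at most one copy of R. So it is a scalar multiple of a polynomial of one of the forms

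$$x^i,\qquad x^iRx^j,\qquad (u'^{-1}R)\,x^j,\qquad x^i(Rv'^{-1}),\qquad u'^{-1}Rv'^{-1},$$

with i,j ≤ m. These span a space of dimension at most (m+1) + (m+1+r(R))². This proves (4.3).

Suppose n ≤ Lℓ_{k−1}. Since Φ_k[T] ⊆ Φ_{k−1}[φ_k[T]], Lemma 3.1, (4.3) and (4.1) give

$$\gamma_{\Phi_k[T]}(n)\le 96\ell_{k-1}^2\big(3(n/\ell_{k-1}+1)^2+\kappa_k\big)\le 96\big(12n^2+f(n)\big).$$

Otherwise n < ℓ_k ≤ 3n. Then γ_T(n/ℓ_k) = 1, and Lemma 3.1 applied to Φ_k gives the bound 96ℓ_k² ≤ 864n². ∎

### 4.2. The algebra

Let W_d be the span of the words in which the positions of the letter y form a d-separated set. It is closed, and it decreases as d increases.

Let N_i be the least N with f(N) ≥ 2^i. We consider only indices i with N_i ≥ B₀. Say that i has *level k* if B_k ≤ N_i < B_{k+1}, and then put d_i = d(N_i,ℓ_k). Each level contains finitely many indices.

**Lemma 4.2.** *If i has level k, there is a closed space*

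$$E_i\subseteq \Phi_k[W_{d_i}]\cap T_{\le 48N_i}\qquad\text{with}\qquad \dim E_i=2^i.$$

*In case (b) it can be taken graded.*

*Proof.* Write d = d_i and take q from Lemma 2.1. The words

$$\prod_{j=1}^q x^{s_j}y\,x^{2d-1-s_j}\qquad(0\le s_j<d)$$

are d^q ≥ 2^i distinct elements of W_d. Their images under Φ_k are linearly independent and have degree at most 4ℓ_k·2dq ≤ 48N_i.

Take a basis of the closure of these images that is adapted to the filtration by degree, and list it in order of nondecreasing degree. In case (b) take it homogeneous. A quotient by a letter lowers degree, so the first 2^i basis elements span a closed space. ∎

Put C = Σ_i E_i. We show that the two-generated algebra A(C) satisfies Theorem A. In case (b) it is graded.

**A(C) is nil.** Let a ∈ T₊ and take k as in (4.2). All but finitely many E_i lie in Φ_k[T]. By Lemma 3.1(2), we have C ⊆ T_{≤h} + ker μ_a for some h. Lemma 3.2 shows that the image of a is nilpotent.

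**Lower bound.** For large n, choose i with N_i ≤ n < N_{i+1}. Then

$$\gamma_C(48n)\ge \dim E_i=2^i>f(n)/2 .$$

**Upper bound.** Let ℓ_{k−1} ≤ n < ℓ_k with k ≥ 2. We bound the contributions to π_n(C) in three groups.

First, the E_i with N_i ≤ 5n have total dimension at most 2f(5n).

Second, the E_i of level at least k lie in Φ_k[T]. They contribute O(f(n)) by Lemma 4.1.

Every remaining index i has N_i > 5n and some level j < k. Then

$$\ell_{k-1}\le n<N_i<B_{j+1}\le \ell_{j+2},$$

so j is k−2 or k−1. Fix one of these levels and let i be its least remaining index. Put ℓ = ℓ_j, d = d_i and m = n/ℓ ≥ 1. All remaining spaces of level j lie in Φ_j[W_d]. By Lemma 3.1 they contribute at most 96ℓ²γ_{W_d}(m).

If m ≤ d, the relevant words contain at most one y, so this is at most 96ℓ²(m+1)² ≤ 384n². If m > d, then ℓ ≤ d and (2.1)–(2.3) give

$$\ell^2\gamma_{W_d}(m)\le \ell^2(m+1)(d+1)^{2m/d}\le (d+1)^{5m/d}\le 2^{5\theta(N_i)n}\le f(5n).$$

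Thus γ_C(n) = O(f(5n)), and Theorem A is proved. ∎

## 5. Proof of Theorem B

This section uses only Section 2, and its notation is independent of Sections 3 and 4. We construct a finitely generated unital algebra A such that γ_A ≼ f and every nonzero quotient of A has growth ≽ f. The quotient of A by any maximal ideal then proves Theorem B.

### 5.1. Diagrams

A **diagram** is an interval of integers together with arrows between its points. Each arrow is labelled y or e, and each point is an endpoint of at most one arrow. The points of a finite diagram are numbered from 0. Finite diagrams can be concatenated, and a^∞ denotes the two-sided periodic concatenation of a.

A diagram on ℤ defines three operators on the F-vector space with basis indexed by ℤ:

- x sends each point s to s+1;
- y sends the tail of each y-arrow to its head and kills all other points;
- e does the same for the e-arrows.

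A word in x^{±1}, y, e acts as a partial injection of ℤ. If it does not kill a point, it moves that point along a **walk**, with one step for each letter.

Call an edge [s,s+1] **slow** if no arrow passes over it. A walk can cross a slow edge only by a step x^{±1}.

### 5.2. Construction

**Parameters.** For i ≥ 0 put M_i = 100^i. For i ≥ 3 let N_i be the least N with f(N) ≥ (M_i/1000)². Then

$$N_i\le M_i/1000,\qquad M_i\le f(N_i).\tag{5.1}$$

Put ℓ₀ = ℓ₁ = 1. Inductively choose integers 3 ≤ i₀ < i₁ < ⋯ and define the remaining ℓ_k so that

$$N_{i_k}\text{ is large for }\ell_k,\qquad M_{i_k-1}\ge \ell_k,\qquad \ell_{k+2}=100^{k+1}M_{i_{k+1}}.$$

Put λ_k = M_{i_{k+1}}/10. Every ℓ_k is a power of 100, and 2ℓ_{k+1} divides both λ_k and ℓ_{k+2}. Moreover,

$$\ell_{k+2}\ge1000\lambda_k,\qquad \sum_{k\ge0}\lambda_k/\ell_{k+2}<\tfrac12 .\tag{5.2}$$

An index i has **level k** if i_k ≤ i < i_{k+1}. In that case ℓ_k divides M_i and 10M_i ≤ λ_k, and we put d_i = d(N_i,ℓ_k).

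**Blocks.** We define diagrams a_k with ℓ_k points and c_k with λ_k points. The first point of a_k will never be an endpoint of an arrow of a_k.

Let a₀ = a₁ be a single point. To form c_k, concatenate λ_k/ℓ_k copies of a_k and add one *gadget*, described below, for each index of level k. Then put

$$a_{k+2}=a_{k+1}^{\,L_k}\,c_k\,a_{k+1}^{\,L_k},\qquad L_k=\frac{\ell_{k+2}-\lambda_k}{2\ell_{k+1}} .$$

**Gadget i.** Write M = M_i, d = d_i and ℓ = ℓ_k, and put P = ⌊M/(3dℓ)⌋. By Lemma 2.1 and (5.1), the integer interval J_i = [0, 3dℓP) has between M/2 and M points.

For 0 ≤ v < P, define the *hub* h_v = 3dℓv. Each v′ with 1 ≤ v′ < P can be written uniquely as dv + j + 1 with 0 ≤ j < d. Call v the parent of v′, and define the *port*

$$p_{v'}=h_v+(d+j)\ell .$$

The gadget consists of the y-arrows

$$2M+h_{v'}\ \longrightarrow\ 2M+p_{v'},\qquad 4M+p_{v'}\ \longrightarrow\ 4M+h_{v'}\qquad(1\le v'<P),$$

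and one e-arrow 2M → 4M, called the *bridge*.

All these endpoints are distinct multiples of ℓ in [2M,5M). In particular they are first points of copies of a_k, so c_k is a diagram. The gadget has two properties.

**(G1)** Every head in the gadget is at distance at least dℓ from every tail in the gadget.

Indeed, hubs and ports are at least dℓ apart, and the two halves of the gadget are at least M apart.

**(G2)** For each p ∈ J_i, there are words u_p and u′_p in x^{±1}, y, of length at most 18N_i, such that u_p takes 2M+p to 2M and u′_p takes 4M to 4M+p.

To prove this, take q from Lemma 2.1. In the tree defined by the parent relation, a vertex of depth t ≥ 1 has number at least d^{t−1}. Since P ≤ M ≤ f(N_i) ≤ d^q, all depths are at most q.

From 2M+p we reach a hub in fewer than 3dℓ steps. Passing from a hub to the hub of its parent takes at most 2dℓ steps. The total is at most 3dℓ + 2qdℓ ≤ 18N_i. The word u′_p follows the reverse route in the second half of the gadget.

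**The algebra.** Each a_{k+1} begins and ends with a_k. So there is a diagram ω on ℤ whose restriction to [−ℓ_k,ℓ_k) is a_ka_k for every k. Let A be the unital algebra generated by the operators x^{±1}, y, e of ω.

Below, a *copy* of a block or gadget means a copy produced by this construction. We record three facts.

**(F1)** For every k, the diagram ω is a concatenation of copies of a_{k+1} and c_k, with arrows of level greater than k added between first points of copies of a_{k+1}. Each copy of c_k lies in the middle of its own copy of a_{k+2}. These copies of a_{k+2} are disjoint and occur with bounded gaps.

The decomposition follows by induction from the definitions of the blocks. For the bounded gaps, apply the decomposition with k+1 in place of k: each copy of c_{k+1} is flanked by copies of a_{k+2}.

**(F2)** Consider a copy of gadget i, of level k, in the coordinates of its copy of c_k. The interval [M_i,6M_i] is a stretch of a_k^∞, and the only additional arrows with an endpoint in it are those of this gadget. Consequently, endpoints of two different copies of gadgets, with indices i ≤ i′, are at distance at least M_i.

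This follows from (F1), from M_{i+1} = 100M_i, and from the fact that a_k contains only gadgets of level at most k−2.

**(F3)** In a_k^∞, at least half of the edges of each period are slow. Hence a walk in a_k^∞ that crosses j full periods has at least jℓ_k/2 steps.

Indeed, for h ≤ k−2 the block a_k contains at most ℓ_k/ℓ_{h+2} copies of c_h, and each arrow of a_k lies in one of these copies. Now apply (5.2).

### 5.3. The lower bound in every quotient

Let e_i be the part of the operator e that comes from the copies of gadget i.

**Lemma 5.1.** *For every i ≥ i₀, the operator e_i belongs to A and generates A as a two-sided ideal.*

*Proof.* By induction on i, the operator b = e − Σ_{i₀≤j<i} e_j belongs to A. We claim that

$$b\,x^{-2M_i}\,b=e_i .$$

On the tail of a bridge of index i, the left side crosses the bridge, returns to its tail, and crosses it again.

Now let s be the head of a bridge of index greater than i. The point s − 2M_i is not the tail of the same bridge, whose length exceeds 2M_i. It is not the tail of a bridge of index i, since s would then be the head of two arrows. By (F2), it is not the tail of another bridge of index greater than i. This proves the claim, so e_i ∈ A.

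The operator Π = x^{−2M_i}e_i is the coordinate projection onto the set of tails of the bridges of index i. By (F1), this set has bounded gaps. So for some h,

$$\prod_{s=0}^{h}\big(1-x^s\Pi x^{-s}\big)=0 .$$

Expanding the product shows that 1 ∈ AΠA. ∎

Fix i and write M = M_i. For p, p′ ∈ J_i consider the word

$$w_{p',p}=u'_{p'}\,e\,u_p .$$

Its length is at most 37N_i < M/2, and it contains the letter e exactly once.

**Lemma 5.2.** *The words w_{p′,p} are linearly independent modulo every proper ideal of A.*

*Proof.* Let s, s′ ∈ J_i. Suppose that w_{p′,p} takes the point 2M+s of some copy of gadget i to the point 4M+s′ of some copy of gadget i.

By (F2) and (F3), the walk is too short to cross [M,2M] or [5M,6M]. So the two copies coincide. For the same reason, the walk can cross [3M,4M] only by the bridge. This must happen at the unique letter e, so u_p takes 2M+s to 2M. Since u_p is a partial injection, s = p. It follows that s′ = p′.

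With Π as in Lemma 5.1, this shows that

$$\Pi\,x^{-2M-s'}\,w_{p',p}\,x^{s}\,\Pi=\begin{cases}\Pi&\text{if }(s,s')=(p,p'),\\ 0&\text{otherwise.}\end{cases}$$

So an ideal containing a nontrivial linear combination of the w_{p′,p} contains Π. By Lemma 5.1 it equals A. ∎

Let Ā be any nonzero quotient of A. For large n, choose i with N_i ≤ n < N_{i+1}. Then

$$\gamma_{\bar A}(37n)\ \ge\ |J_i|^2\ \ge\ M_i^2/4\ >\ (M_{i+1}/1000)^2\ >\ f(n).\tag{5.3}$$

### 5.4. The upper bound

Let n be large. Let i be the largest index with N_i ≤ 20n, let k ≥ 1 be its level, and put M = M_i. Then

$$M^2\le10^6f(20n),\qquad n<N_{i+1}\le M/10 .\tag{5.4}$$

Let ω′ be obtained from ω by deleting all gadgets of index greater than i. Write y = y′ + y″ and e = e′ + e″, where y′ and e′ are the operators of ω′. A **small word** is a word of length at most n in x^{±1}, y′, e′.

**Step 1. A walk of at most n steps in ω′ has diameter at most ρ := 25M.**

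An arrow of level j < k lies in a copy of c_j. An arrow of level k in ω′ lies within the first 5M points of a copy of c_k. Put b_j = λ_j for j < k and b_k = 5M. Then b_j ≤ λ_j for all j ≤ k, and Σ b_j ≤ 6M.

By (F1), the copies of c_j begin at least ℓ_{j+2} apart. So among any t consecutive edges, the number that are not slow in ω′ is at most

$$\sum_{j\le k}b_j\,(t/\ell_{j+2}+2)\le t/2+12M .$$

If a walk of at most n steps visits two points at distance t, then n ≥ t/2 − 12M. By (5.4), t ≤ 25M.

**Step 2. The small words span a space of dimension O(M²).**

The *window* at a point s is the restriction of ω′ to [s−ρ,s+ρ], taken up to translation. It retains the arrows with both ends in this interval. We show that there are O(M) different windows.

By (F1), ω′ is a concatenation of copies of a_{k+1} and c′_k. Here c′_k is c_k with the gadgets of index greater than i deleted.

A window that meets a copy of c′_k lies in the surrounding copy of a_{k+2}, by (5.2). So it is determined by its position relative to c′_k. There are O(M) positions in which it meets the first 5M points or the last point of c′_k. In any other position it is a window of a_k^∞, and there are at most ℓ_k ≤ M of those.

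A window that meets no copy of c′_k is a window of a_{k+1}^∞. If it meets a copy of c_{k−1}, it has at most λ_{k−1} + 2ρ = O(M) possible positions modulo ℓ_{k+1}. Otherwise it is again a window of a_k^∞. This completes the count.

By Step 1, the window at s determines whether a given small word kills s, and the displacement if it does not. So each small word is a sum of operators x^tΠ_W, where |t| ≤ ρ and Π_W projects onto the points with window W. There are O(M²) such operators.

**Step 3. The remaining products.**

Expand a word of length at most n using y = y′ + y″ and e = e′ + e″. Besides a small word, we obtain products

$$v_0Y_1v_1\cdots Y_gv_g,\qquad g\ge1,\tag{5.5}$$

where each Y_j is y″ or e″, and the v_j are small words of total length at most n.

Divide the deleted gadgets into three classes: those of level k, those of level k+1, and those of level at least k+2. Split y″ and e″ accordingly, and expand again.

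By (F2), endpoints of different copies of deleted gadgets are at least M_{i+1} > ρ apart. So a walk along (5.5) uses only one copy of a deleted gadget. In particular, in a nonzero product all the Y_j belong to the same class.

Within one class, all endpoints of arrows have the same window in ω′. For the first class it is the window of a_k^∞ at the beginning of a period, by (F2). For the other two classes it is the corresponding window of a_{k+1}^∞. For the third class we also use that every a_h with h ≥ k+2 begins and ends with a_{k+1}^{L_k}, whose length exceeds ρ.

Let v be a small word and Y the y-operator or e-operator of one class. Since v is a partial injection, it follows that vY is 0 or x^sY for some |s| ≤ ρ. Likewise Yv is 0 or Yx^s for some |s| ≤ ρ. Hence every nonzero product (5.5) equals

$$x^{s_0}Y_1x^{s_1}\cdots Y_gx^{s_g},\qquad |s_j|\le\rho,\tag{5.6}$$

where s_j is the displacement produced by v_j. There are O(M²) such products with g = 1.

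Suppose g ≥ 2. Each s_j with 0 < j < g is the displacement from a head to a tail of the same gadget. In the third class this is impossible, by (G1) and ℓ_{k+2} > ρ.

Fix one of the first two classes, and let ℓ be ℓ_k or ℓ_{k+1} accordingly. Let i′ be the least index in the class and put d = d_{i′}. This is the least value of d_j in the class. By (G1), each inner exponent s_j is a multiple of ℓ with |s_j| ≥ dℓ.

The walks of the v_j stay within windows of the periodic diagram with period ℓ. So (F3) gives

$$\sum_{0<j<g}|s_j|\le2n,\qquad |s_0|,\,|s_g|\le 2n+\ell .$$

Put m = 2n/ℓ. Then 1 ≤ g−1 ≤ m/d. We count the choices in (5.6), using (2.3) and d ≥ 2ℓ.

- The partial sums of the numbers |s_j|/ℓ, for 0 < j < g, form a d-separated subset of [1,m]. This gives at most (d+1)^{2m/d} choices.
- The signs of these exponents and the labels of the Y_j give at most 2^{2g−1} ≤ 8^{m/d} ≤ (d+1)^{2m/d} choices.
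- Each of s₀ and s_g has at most 3ℓ(m+1) ≤ (d+1)^{3m/d} values.

Since N_{i′} > 20n, inequalities (2.2) and (2.1) bound the number of products in this class with g ≥ 2 by

$$(d+1)^{10m/d}\le 2^{20\,\theta(N_{i'})\,n}\le f(20n).$$

Combining Steps 2 and 3 with (5.4), we obtain

$$\gamma_A(n)\le O(M^2)+2f(20n)=O(f(20n)).$$

Finally, let Ā be the quotient of A by a maximal ideal. It is finitely generated, simple and unital. It inherits the upper bound from A and satisfies the lower bound (5.3). Hence γ_Ā ∼ f, and Theorem B is proved. ∎
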